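\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\epsilon}
\renewcommand{\d}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ph}{\varphi}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathbb X}
\newcommand{\T}{\mathcal T}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\En}{\mathcal E}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{The critical $2d$ stochastic heat flow on narrow domains\\ and the KPZ equation on graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
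We study the heat equation with multiplicative noise in a narrow planar channel with reflecting walls, when the correlation length of the noise is small, possibly arbitrarily small, compared with the width. A single effective coupling constant decides between a deterministic limit, extinction, and convergence to the stochastic heat equation with space-time white noise on the graph of the channel. As a consequence, the critical $2d$ stochastic heat flow, which we construct in the channel, converges to the Hopf--Cole solution of the KPZ equation on the graph.
\end{abstract}

\section{Introduction}

Let $G\subset\R^2$ be a smooth bounded domain and, for $\e\in(0,1]$, let $G_\e=\{(x,\e y):(x,y)\in G\}$. This paper is concerned with the It\^o equation
\begin{equation}\label{eq:v}
\left\{\begin{array}{l}
\partial_tv=\frac12\Delta v+\beta\,v\,\xi_\d\quad\text{in }G_\e,\\[4pt]
\partial_nv=0\ \text{ on }\partial G_\e,\qquad v(0,x,y)=u_0(x,y/\e),
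\end{array}\right.
\end{equation}
where $\beta>0$ and $\xi_\d$ is a space-time white noise, mollified in space at a scale $\d\ll\e$. Up to a constant drift, $\log v$ solves the two-dimensional KPZ equation in the channel.

Collapsing each connected component of each vertical section of $G$ to a point gives a graph $\Gamma$, which carries the image $\nu$ of the Lebesgue measure. Freidlin and Wentzell \cite{FW} showed that the reflected Brownian motion in $G_\e$ converges to a diffusion on $\Gamma$, with a generator $\bar L$. Building on this, Cerrai and Freidlin \cite{CF} derived an SPDE on $\Gamma$ from a reaction-diffusion equation in $G_\e$ with additive noise of trace class. Cerrai and Hsu \cite{CH} then allowed covariances in any Schatten class. In both works the noise, read in $G$, does not depend on $\e$, and the limit is found by averaging over the sections. For SPDEs on graphs obtained from particle systems, see \cite{Fan}.

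The basic equation with multiplicative noise on $\Gamma$ is
\begin{equation}\label{eq:graph}
\partial_t\bar u=\bar L\bar u+\sqrt\kappa\,\bar u\,\bar\xi,
\end{equation}
with $\bar\xi$ a space-time white noise relative to $dt\,d\nu$. The function $\log\bar u$ is the Hopf--Cole solution of the KPZ equation on $\Gamma$. Equation \eqref{eq:graph} is well posed in the It\^o sense, whereas \eqref{eq:v} with $\d=0$ is scaling critical and is not. In the whole plane, there is a transition at $\beta^2\log\frac1\d=2\pi$ \cite{BC98,CSZ17}. In the window
\begin{equation}\label{window}
2\log\frac1\d-\frac{4\pi}{\beta^2}+c_\rho\longrightarrow\theta\in\R,
\end{equation}
where $c_\rho$ depends on the mollifier, the solution converges as $\d\to0$ to a process of random measures. This is the \emph{critical $2d$ stochastic heat flow} of Caravenna, Sun and Zygouras \cite{CSZ23} (see \cite{Ts} for the mollified equation). For multiplicative white noise, the problem of \cite{CF} therefore asks whether this flow, confined to a narrow channel, turns into the KPZ equation on the graph.

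We prove that it does, and we determine the limit of \eqref{eq:v} for all noise intensities. The relevant quantity is
\begin{equation}\label{m}
m=\e\Big(\frac1{\beta^2}-\frac1{2\pi}\log\frac1\d\Big).
\end{equation}
Let $u(t,x,y)=v(t,x,\e y)$, and suppose that $\e\to0$, $\d/\e\to0$ and $m\to m_\infty\in[-\infty,+\infty]$. No lower bound on $\d$ is imposed. Our main result, Theorem \ref{main}, states that
\begin{equation}\label{result}
\begin{array}{ll}
u\to\bar u\ \text{ in law, with }\ \kappa=1/m_\infty,&\text{if }0<m_\infty\le+\infty,\\[3pt]
u\to0\ \text{ in probability, in }L^1(G),\text{ for }t>0,\qquad&\text{if }m_\infty\le0.
\end{array}
\end{equation}
In the first case all moments of the observables $\ip{u(t),\psi}$ converge. Moreover, the logarithm of $u$, once $u$ is averaged on any vanishing length scale of the form $e^{-o(1/\e)}$, converges to the solution of the KPZ equation on $\Gamma$.

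Averaging over the sections would predict $\kappa=\lim\beta^2/\e$. For $0<\kappa<\infty$, this is correct only if $\e\log\frac1\d\to0$. When $\e\log\frac1\d\to\infty$, averaging predicts that the noise disappears. The limit is nevertheless random, and the convergence cannot hold in probability (Remark \ref{rem:chaos}).

Since \eqref{result} is uniform in $\d$, the mollification can be removed first. In Theorem \ref{shf} we show that, for fixed $\e$ and under \eqref{window}, the solution of \eqref{eq:v} has a universal random limit $\mathcal Z^{\e,\theta}$. This is the stochastic heat flow in $G_\e$ with reflecting walls. In Corollary \ref{cor} we conclude that
\begin{equation}\label{result2}
\e\,\theta_\e\to-\frac{4\pi}\kappa\quad\Longrightarrow\quad\mathcal Z^{\e,\theta_\e}_{0,t}u_0\to\bar u(t)\quad\text{in law},
\end{equation}
while the flow dies out if $\liminf\e\theta_\e\ge0$. For a straight strip, the limit is the classical stochastic heat equation on $\R$ (Remark \ref{rem:strip}). We do not include a reaction term as in \cite{CF}, since the linear structure of \eqref{eq:v} is used throughout.

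We know of no earlier result that obtains the one-dimensional KPZ equation as a limit of the critical flow. The convergence theorems of \cite{CSZ23,Ts} and the recent universality theorem of \cite{DHP} concern the whole plane. There, the fluctuations for $\theta\to-\infty$ are Gaussian \cite{CCR}, and the KPZ process at the critical point is a different object \cite{B+}. The KPZ equation is known to arise from one-dimensional polymers at weak disorder \cite{AKQ}, and from the Wick-ordered planar equation with time-independent noise \cite{QRV}. At the level of moments, \eqref{m} is an attractive, two-dimensional relative of Olshanii's effective coupling for bosons in a waveguide \cite{Ol}; see \cite{SY} for a rigorous reduction in the repulsive three-dimensional case.

The proof starts from two known ideas. One is the resolvent expansion of the delta-Bose gas, used by Gu, Quastel and Tsai \cite{GQT} to control moments. The other is Lindeberg's exchange of time blocks, as in Tsai \cite{Ts} (see also \cite{CSZ23}). Their implementation in the plane relies on explicit kernels and translation invariance. In $G_\e$ neither is available, the curvature of the boundary is of order $\e^{-2}$, and a heat kernel can be twice as large at the wall as in the bulk. On the other hand, the two terms in \eqref{m} must cancel up to $o(1)$, however large they are. We deal with this in three steps.

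First, we show that the wall adds only $O(\e)$ to the two-particle interaction, by a Hardy-type inequality. Second, we derive the many-particle inequality of \cite[Lemma 3.1]{DFT} and \cite[Lemma 6.8]{CSZ23} from an on-diagonal heat kernel bound alone, so that it holds uniformly in $\e$. Third, we show that the resulting bounds make the limit law a function of the \emph{two}-particle semigroup. This allows us to replace \eqref{eq:v} by an equation with a much longer correlation length, to which averaging does apply.

\section{Some notations and preliminaries}

\subsection{The channel and the graph}

We assume that $G$ is bounded, open and connected, with a $C^3$ boundary, and satisfies conditions I--IV of \cite{CF}:
\begin{itemize}
\item $\partial G$ has vertical tangents above finitely many $x$ only;
\item each vertical section is a finite union of intervals, which have positive length away from those $x$;
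\item the inner normals at the vertical tangencies belonging to one vertex of $\Gamma$ have the same direction.
\end{itemize}
Let $\Pi:G\to\Gamma$ be the projection. On the $k$-th edge, $d\nu=l_k(x)\,dx$, where $l_k(x)$ is the length of the corresponding interval, and $\bar Lf=(2l_k)^{-1}(l_kf')'$. At each vertex, $f$ is continuous and the outgoing fluxes $l_kf'$ add up to zero. We write $\bar S(t)=e^{t\bar L}$, $f^\vee=f\circ\Pi$, and $\ph^\wedge$ for the average of $\ph$ over the fibres of $\Pi$.

Let $H=L^2(G)$. The norm of $L^p$ is $|\cdot|_p$, and $\|\cdot\|$, $\|\cdot\|_\HS$ are the operator and Hilbert--Schmidt norms. Let $L_\e$ be the generator of the form
\[\En_\e(\ph)=\tfrac12\int_G\big(|\partial_x\ph|^2+\e^{-2}|\partial_y\ph|^2\big),\qquad\ph\in H^1(G).\]
Its semigroup is $S_\e(t)$, with kernel $p_t$. By \cite[Corollary 5.3]{CF} (see also \cite{PR}), for $t>0$ and $\ph\in H$,
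\begin{equation}\label{strong}
\lim_{\e\to0}S_\e(t)\ph=S_0(t)\ph:=(\bar S(t)\ph^\wedge)^\vee\quad\text{in }H.
\end{equation}
Conditions I--IV serve only to describe this limit in terms of $\Gamma$.

\subsection{The equation in the channel}

Fix an even $\rho\in C^\infty_c(\R^2)$, with $\rho\ge0$ and $\int\rho=1$, supported in the ball of radius $1/2$. Set $R=\rho*\rho$ and $R_\d=\d^{-2}R(\cdot/\d)$. The noise $\xi_\d$ is the convolution of a white noise with $\d^{-2}\rho(\cdot/\d)$. The function $u(t,x,y)=v(t,x,\e y)$ solves
\begin{equation}\label{eq:u}
du=L_\e u\,dt+\sqrt\si\,u\,Q\,dW,\qquad\si=\beta^2/\e.
\end{equation}
Here $W$ is a cylindrical Wiener process in $L^2(\R^2)$, and $Q$ is the convolution with $\e\d^{-2}\rho(x/\d,\e y/\d)$, followed by restriction to $G$. The kernel of $QQ^*$ is
\[r(z,z')=\e R_\d(x-x',\e(y-y')),\qquad\text{and}\qquad\int_Gr(z,z')\,dz'\le1.\]

Let $Z_{s,t}\ph$ be the solution of \eqref{eq:u} at time $t$, started from $\ph$ at time $s$. By the Feynman--Kac formula (as in \cite{BC95}), $Z_{s,t}$ has a positive kernel, $Z_{s,t}=Z_{s',t}Z_{s,s'}$, and the operators of disjoint time intervals are independent. Moreover $\E Z_{s,t}=S_\e(t-s)$ and
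\begin{equation}\label{FK}
\E Z_{s,t}^{\otimes N}=U_N(t-s):=e^{(t-s)\A_N},\qquad\A_N=\sum_{i=1}^NL_\e^{(i)}+\si\sum_{i<j}r(z_i,z_j).
\end{equation}
The semigroup $U_N$ is symmetric on $L^2(G^N)$, and $U_N(t)1$ is nondecreasing in $t$.

We work along sequences $(\e_n,\d_n,\beta_n)$ and omit the index $n$. Two types of sequence will appear:
\begin{itemize}
\item[(N)] $\e\to0$, $\d/\e\to0$ and $m\to1/\kappa$, with $\kappa\in[0,\infty)$;
\item[(C)] $\e$ is fixed, $\d\to0$ and \eqref{window} holds.
\end{itemize}
To match the parameter $\theta$ of \cite{Ts}, we take
\[c_\rho=2\log2-2\gamma-2\iint R(w)R(w')\log|w-w'|\,dw\,dw',\]
where $\gamma$ is Euler's constant.

\subsection{The equation on the graph}

For $\ph\in H$, let $\bar Z_{s,t}\ph$ be the adapted solution, bounded in $L^2(\Omega;H)$ on finite time intervals, of
\begin{equation}\label{eq:bar}
\bar Z_{s,t}\ph=S_0(t-s)\ph+\sqrt\kappa\int_s^tS_0(t-s')\big(\bar Z_{s,s'}\ph\;Q_0\,dW(s')\big),
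\end{equation}
where $Q_0$ is the restriction to $G$. Lemma \ref{heat} below gives $\|S_0(t)f\cdot\|_\HS^2\le c(1+t^{-3/4})|f|_2^2$, so that \eqref{eq:bar} has a unique solution by Picard iteration. The process $(Q_0W)^\wedge$ is a cylindrical Wiener process in $L^2(\Gamma,\nu)$. Hence $\bar Z_{0,t}u_0=\bar u(t)^\vee$, where $\bar u$ is the mild solution of \eqref{eq:graph} with initial condition $u_0^\wedge$.

\section{The Neumann problem: estimates uniform in the width}

In this section constants do not depend on $\e$. From now on $\tau:=\e^4$.

\begin{Lemma}\label{heat}
We have $p_t\le k(t):=c\max\{\e/t,\,t^{-3/4},\,1\}$. As $\e\to0$, $\|S_\e(t)-S_0(t)\|_\HS\to0$ for every $t>0$, and the kernel $p^0_t$ of $S_0(t)$ is bounded by $c(1+t^{-3/4})$.
\end{Lemma}

\begin{proof}
The domain $G$ is a union of discs of a fixed radius $r_0$. For small $a>0$, put $b=\min\{\sqrt a,a/\e\}\ge a$ and $I=[-a,a]\times[-b,b]$. We claim that, if $z$ lies in one of these discs, then $z+\zeta$ lies in the same disc for all $\zeta$ in a subset of $I$ of area at least $ab/c$.

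Center the disc at $0$ and assume that $z=(x,y)$ with $x,y\ge0$. The claim is clear if $|z|\le r_0/2$. Otherwise take $\zeta=(-s,-t)$ with $s\in[0,a]$, $t\in[0,b]$. It suffices to have $s^2+t^2\le2xs+2yt$. If $x\ge r_0/4$, this holds for $s\ge a/2$ and $t^2\le r_0b^2/8$. If $y\ge r_0/4$, it holds for $t\ge b/2$. The claim follows.

Integrating $\nabla\ph$ along the segments $[z,z+\zeta]$ and averaging in $\zeta$, we get
\[|\ph(z)|\le\frac c{ab}\int_I\Big[(1_G|\ph|)(z+\zeta)+\int_0^11_G\big(a|\partial_x\ph|+b|\partial_y\ph|\big)(z+s\zeta)\,ds\Big]d\zeta.\]
Since $b\le a/\e$, the inequalities of Young and Minkowski give
\begin{equation}\label{nash}
|\ph|_2^2\le ca^2\En_\e(\ph)+n(a)|\ph|_1^2,\qquad n(a)=c\max\{a^{-3/2},\e a^{-2}\}.
\end{equation}
Let $|\ph|_1=1$ and $y(t)=|S_\e(t)\ph|_2^2$. By \eqref{nash}, $y'\le-y/(ca^2)$ as long as $y\ge2n(a)$. As $n(a/2)\le4n(a)$, the function $y$ goes from $2n(a/2)$ down to $2n(a)$ in a time at most $ca^2$. Summing over dyadic scales gives $y(ca^2)\le2n(a)$. This bounds $S_\e(t)$ from $L^1$ to $L^2$, and the bound on $p_t$ follows by symmetry. The bound on $p_t^0$ then follows from \eqref{strong}.

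The operators $S_\e(t)$ are uniformly bounded from $H$ to $H^1(G)$. By Rellich's theorem and symmetry, \eqref{strong} therefore holds in operator norm. Finally,
\[\|S_\e(2t)-S_0(2t)\|_\HS\le\|S_\e(t)-S_0(t)\|\,\big(\|S_\e(t)\|_\HS+\|S_0(t)\|_\HS\big)\to0.\qedhere\]
\end{proof}

We shall often use that
\begin{equation}\label{k}
k(t)=\frac{c\e}t\ \text{ for }t\le\tau,\qquad k(t)\le c(1+t^{-3/4})\ \text{ for }t\ge\tau.
\end{equation}
In particular, $\int_\tau^\infty e^{-\la t}k(t)\,dt\le c\la^{-1/4}$ for $\la\ge1$. The next lemma uses an interpolation argument that is classical for parabolic equations \cite{Gi}.

\begin{Lemma}\label{marc}
For $1<p<\infty$ and $\la\ge1$,
\[\int_0^\infty e^{-\la t}|S_\e(t)f|_\infty^p\,dt\le c_p(\e+\la^{-1/4})|f|_p^p.\]
\end{Lemma}

\begin{proof}
For $t\ge\tau$, use $|S_\e(t)f|_\infty^p\le k(t)|f|_p^p$. On $(0,\tau)$, consider the sublinear map that sends $f$ to the function $t\mapsto|S_\e(t)f|_\infty$. It is a contraction in $L^\infty$. By \eqref{k}, it is of weak type $(1,1)$ with constant $c\e$. The Marcinkiewicz theorem concludes the proof.
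\end{proof}

We now turn to the effect of the wall, working in the coordinates of $G_\e$. Let $q_t$ and $q_t^D$ be the Neumann and Dirichlet heat kernels of $G_\e$, and $g_t$ the heat kernel of $\R^2$. Set $q_t^\partial=q_t-q_t^D$. Let $g_t^\partial$ be the part of $g_t$ due to the paths that meet $\partial G_\e$ before time $t$. All these kernels are symmetric.

\begin{Lemma}\label{wall}
For $1<p<\infty$, the kernels $\int_0^\tau q_t^\partial\,\frac{dt}t$ and $\int_0^\tau g_t^\partial\,\frac{dt}t$ define operators of norm at most $c_p$, on $L^p(G_\e)$ and $L^p(\R^2)$ respectively.
\end{Lemma}

\begin{proof}
Transport \eqref{nash} to $G_\e$ and optimize over $a\le\e^2/c$. This gives the Nash inequality
\[|f|_2^4\le c\big(|\nabla f|_2^2+\tau^{-1}|f|_2^2\big)|f|_1^2.\]
By \cite[Theorem 3.25]{CKS}, such an inequality implies that $q_t(z,z')\le ct^{-1}e^{-|z-z'|^2/(ct)}$ for $t\le\tau$, with a constant that depends only on the Nash constant.

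Let $d$ be the distance to $\partial G_\e$. An ellipse with semi-axes $r_0$ and $\e r_0$ contains a disc of radius $\e^2r_0$ tangent to it at any prescribed point. So $G_\e$ satisfies the interior and exterior sphere conditions with radius $\e^2/c$. Consequently, in a square of side $\sqrt t\le\e^2$, the set $\{d\le a\}$ has area at most $ca\sqrt t$. Summing over a grid of such squares, we find $\int q_t(z,\cdot)d^{-1/2}\le ct^{-1/4}$. By Jensen's inequality,
\[\int q_t(z,\cdot)\,d^{-2s}\le ct^{-s},\qquad0<s\le1/4.\]
A path started at $z$ meets the wall before time $t$ with probability at most $ce^{-d(z)^2/(4t)}$. The Cauchy--Schwarz inequality now gives
\[\int_0^\tau\frac{dt}t\int q_t^\partial(z,\cdot)\,d^{-s}\le c\int_0^\infty e^{-d(z)^2/(8t)}t^{-1-s/2}\,dt=c_s\,d(z)^{-s}.\]
Schur's test, with a small negative power of $d$ as the weight, proves the claim. The same argument applies to $g^\partial_t$.
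\end{proof}

\section{The moments of the solution}

Fix $N\ge2$. For a pair $a=\{i,j\}\subset\{1,\dots,N\}$, let $r_a=r(z_i,z_j)$. Let $\X_p$ be the $\ell^p$ sum, over all pairs, of the spaces $L^p(G^N,r_a\,dz)$. Define $\T:L^p(G^N)\to\X_p$ by $(\T\Phi)_a=\Phi$, so that $\T^*f=\sum_ar_af_a$. The potential in \eqref{FK} is then $\si\T^*\T$. For $\la\ge1$, set
\[\G_\la=\int_0^\infty e^{-\la t}S_\e(t)^{\otimes N}dt,\qquad K_\la=\T\G_\la\T^*.\]
Since $S_\e(t)^{\otimes N}r_a\le k(t)$, Jensen's inequality gives, for $1<p<\infty$,
\begin{equation}\label{TG}
\|\T S_\e(t)^{\otimes N}\|_{L^p\to\X_p}\le c\,k(t)^{1/p},\qquad\|\T\G_\la\|_{L^p\to\X_p}\le c\la^{-1+1/p}.
\end{equation}
When $N=2$, we write $K_\la=K^<+K^>$, where the two terms are the contributions of $t<\tau$ and of $t>\tau$.

\begin{Lemma}\label{K}
For $1<p<\infty$ there is $c=c(G,\rho,N,p)$ such that, for all $\e,\d\le1\le\la$,
\[\|K_\la\|_{\X_p}\le\frac\e{4\pi}\log_+\frac1{\la\d^2}+c\,(\e+\la^{-1/4}).\]
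For $N=2$ we have, more precisely, $\|K^<\|\le\frac\e{4\pi}\log_+\frac1{\la\d^2}+c\e$ and $\|K^>\|\le c\la^{-1/4}$.
\end{Lemma}

\begin{proof}
All kernels are positive, so we may test against $f,g\ge0$.

\emph{Step 1: $N=2$.} With respect to the measure $r\,dz$, the operator $\T S_\e(t)^{\otimes2}\T^*$ has the symmetric kernel $p_t\otimes p_t$. Its rows have mass at most $k(t)$, and the bound on $K^>$ follows. For $t<\tau$ we use
\[q_t\otimes q_t\le q_t^D\otimes q_t^D+q_t^\partial\otimes q_t+q_t\otimes q_t^\partial.\]
As $q_t^D\le g_t$, the first term contributes a symmetric kernel whose rows have mass at most
\[\e\int_0^\infty e^{-\la t}\sup(g_{2t}*R_\d)\,dt\le\e\int_0^\infty e^{-\la t}\min\Big\{\frac1{4\pi t},\frac c{\d^2}\Big\}dt\le\frac\e{4\pi}\log_+\frac1{\la\d^2}+c\e.\]
For the second term, put $\bar f(z_1)=\int f(z_1,z_2)r(z_1,z_2)\,dz_2$, so that $|\bar f|_p\le|f|_{\X_p}$. We bound the kernel of the second particle by $k(t)=c\e/t$. The contribution to $\ip{g,K^<f}$ is then at most $c\e\int_0^\tau\ip{\bar g,S^\partial(t)\bar f}\frac{dt}t$, where $S^\partial(t)$ is the operator $q_t^\partial$ read in $G$. By Lemma \ref{wall}, this is at most $c\e|f|_{\X_p}|g|_{\X_{p'}}$. The third term is treated in the same way.

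\emph{Step 2: diagonal blocks.} In the block $(a,a)$, the other $N-2$ particles evolve by contractions of $L^p$. We take the $L^p$ norm of $f$ and the $L^{p'}$ norm of $g$ in their variables, and apply Step 1.

\emph{Step 3: off-diagonal blocks.} Let $a\ne b$, and choose $i\in a\setminus b$ and $l\in b\setminus a$. We have to estimate $\int_0^\infty e^{-\la t}I_t\,dt$, where
\[I_t=\iint f(z)\,r_a(z)\prod_{j=1}^Np_t(z_j,z_j')\;g(z')\,r_b(z')\,dz\,dz'.\]
Let $f_t$ be the function obtained by applying $S_\e(t)$ to $f$ in the $l$-th variable and taking the supremum in that variable. Define $g_t$ likewise, with the $i$-th variable. The factor $r_a$ does not involve $z_l$, and $r_b$ does not involve $z_i'$. Integrating these two variables gives $I_t\le\int f_tg_t\,d\mu_t$, where
\[d\mu_t=r_a(z)\,r_b(z')\prod_{j\ne i,l}p_t(z_j,z_j')\,\prod_{j\ne l}dz_j\prod_{j\ne i}dz_j'.\]
Integrating first $z_l'$, and then the other primed variables, shows that the $z$-marginal of $\mu_t$ is at most $r_a\prod_{j\ne l}dz_j$. Symmetrically, the $z'$-marginal is at most $r_b\prod_{j\ne i}dz_j'$. We now use H\"older's inequality for $e^{-\la t}d\mu_t\,dt$, and Lemma \ref{marc} with the remaining variables frozen. This yields
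\[\int_0^\infty e^{-\la t}I_t\,dt\le c(\e+\la^{-1/4})\,|f|_{L^p(r_a)}\,|g|_{L^{p'}(r_b)}.\qedhere\]
\end{proof}

From now on, constants may depend on the sequence of parameters and on a time horizon $T\ge1$. Estimates are meant for $n$ large enough.

\begin{Lemma}\label{U}
Assume {\rm(N)} or {\rm(C)}. For all $N\ge2$, $1<p<\infty$ and $0<t\le T$,
\[\|U_N(t)\|_{L^2}\le c,\qquad\|\si\T U_N(t)\|_{L^2\to\X_2}\le\frac c{\sqrt t},\qquad|U_N(t)1|_p\le c.\]
Moreover, for every sufficiently large $\la$, we have $\A_N<\la$ and
\begin{equation}\label{res}
(\la-\A_N)^{-1}=\G_\la+(\T\G_\la)^*(\si^{-1}-K_\la)^{-1}\T\G_\la.
\end{equation}
\end{Lemma}

\begin{proof}
We have $\si^{-1}=m+\frac\e{2\pi}\log\frac1\d$. If $\la\d^2\le1$, Lemma \ref{K} gives
\[\si^{-1}-\|K_\la\|_{\X_p}\ge m+\frac\e{4\pi}\log\la-c(\e+\la^{-1/4}).\]
Under either assumption, we can fix $\la$ so that the right side stays above a positive constant, both for the given $p$ and for $p=2$. By positivity of the kernels, the lower bound on the left side persists when $\la$ increases.

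For $p=2$, the inequality $\si\|K_\la\|<1$ says that $\|\si\G_\la^{1/2}\T^*\T\G_\la^{1/2}\|<1$. Hence $\A_N<\la$, which gives the first estimate, and \eqref{res} is the sum of the Neumann series. By \eqref{res} and \eqref{TG}, for $\mu\ge\la$,
\[\|\si\T(\mu-\A_N)^{-1}\|=\|(\si^{-1}-K_\mu)^{-1}\T\G_\mu\|\le c\mu^{-1/2}.\]
Take $\mu=\la+1/t$. The spectral theorem gives $\|(\mu-\A_N)U_N(t)\|\le e^{\la t}/t$, and the second estimate follows.

Finally, by monotonicity in $t$, we have $U_N(t)1\le\la e^{\la t}(\la-\A_N)^{-1}1$. The Neumann series in \eqref{res} also converges in $\X_p$. The outer factors are bounded by \eqref{TG}, used with $p$ and with $p'$. This proves the third estimate.
\end{proof}

\begin{Lemma}\label{mass}
Assume {\rm(N)} or {\rm(C)}, and let $M_t=\ip{1,Z_{0,t}1}$. For $t\le T$,
\begin{equation}\label{M}
\si\ip{r,U_2(t)1}\le c,\qquad\E(M_t-M_0)^2\le ct,\qquad\E(M_t-M_0)^4\le ct^{3/2}.
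\end{equation}
If $u_0$ and $f$ are bounded and $\En_\e(f)$ is bounded along the sequence, then $u(t)=Z_{0,t}u_0$ satisfies
\begin{equation}\label{tight}
\E\ip{u(t)-u(s),f}^4\le c|t-s|^{3/2},\qquad s,t\le T.
\end{equation}
\end{Lemma}

\begin{proof}
The first bound follows from $U_2(t)1\le U_2(T)1$ and Lemma \ref{U}. Let $y(t)=Z_{0,t}1$. The martingale $M$ has bracket $B_t=\si\int_0^t\ip{r,y(s)^{\otimes2}}ds$, and this gives the second bound.

By the Markov property, $\E[B_{t+h}-B_t\,|\,\mathcal F_t]=\ip{w_h,y(t)^{\otimes2}}$, where $w_h=\int_0^hU_2(s)\si\T^*1\,ds$. The function $w_h$ increases with $h$, and $|w_h|_2\le c\sqrt h$ by Lemma \ref{U} and duality. For $s+h\le T$ we get
\begin{align*}
\E(B_{s+h}-B_s)^2&=2\int_s^{s+h}\E\big[\si\ip{r,y(t)^{\otimes2}}\ip{w_{s+h-t},y(t)^{\otimes2}}\big]dt\\
&\le2h\int_{G^4}\si\,r(z_1,z_2)\,w_h(z_3,z_4)\,U_4(T)1\,dz\le ch\,|w_h|_2\,|\si\T U_4(T)1|_{\X_2}\le ch^{3/2}.
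\end{align*}
The third bound follows from Burkholder's inequality.

For $s<t$, the quantity $\ip{u(t)-u(s),f}$ is the sum of $\ip{u(s),S_\e(t-s)f-f}$ and a stochastic integral. Since $|u|\le|u_0|_\infty\,y$, the bracket of the latter is at most $c(B_t-B_s)$. By Lemma \ref{U}, the fourth moment of the former is at most $c|S_\e(t-s)f-f|_2^4\le c(t-s)^2\En_\e(f)^2$. This proves \eqref{tight}.
\end{proof}

\section{A comparison result}

We consider two sequences $(\e,\d,\beta)$ and $(\e,\d',\beta')$ with the same widths, and possibly with different mollifiers. Objects related to the second one carry a prime. For bounded functions $\ph_j,\psi_j$ and times $0\le s_j<t_j\le T$, with $j$ in a finite set, put
\[\Sigma=\sum_j\ip{\psi_j,Z_{s_j,t_j}\ph_j},\qquad\Sigma'=\sum_j\ip{\psi_j,Z'_{s_j,t_j}\ph_j}.\]
The exchange scheme below is that of \cite{Ts}. The bound on the remainder comes from positivity and H\"older's inequality, and needs no information on the kernels.

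\begin{Lemma}\label{centered}
The kernel $C_N(h)$ of $\E(Z_{0,h}-S_\e(h))^{\otimes N}$ satisfies $0\le C_N(h)\le U_N(h)$. Under {\rm(N)} or {\rm(C)}, for $N=2,4$ and $h\le T$,
\[|\ip{\Psi,C_N(h)\Phi}|\le c\,h^{\alpha_N}|\Psi|_{12}|\Phi|_{12},\qquad\alpha_2=\tfrac56,\quad\alpha_4=\tfrac54.\]
\end{Lemma}

\begin{proof}
In the Feynman--Kac formula for $U_N(h)$, write the weight of the paths as $\prod_a(1+f_a)$, where $f_a=\exp(\si\int_0^hr_a)-1\ge0$, and expand the product. By inclusion-exclusion, $C_N(h)$ retains exactly the sets of pairs that cover $\{1,\dots,N\}$. This proves the first claim. H\"older's inequality for the measure $C_N(h)\,dz\,dz'$ gives
\[|\ip{\Psi,C_N(h)\Phi}|\le\ip{1,C_N(h)1}^{5/6}\,\ip{\Psi^6,U_N(h)\Phi^6}^{1/6}.\]
Since $\ip{1,C_N(h)1}=\E(M_h-M_0)^N$, we conclude by \eqref{M} and Lemma \ref{U}.
\end{proof}

\begin{Theorem}\label{compare}
Suppose that both sequences satisfy {\rm(N)}, or that both satisfy {\rm(C)}. If $\|U_2(t)-U_2'(t)\|\to0$ for every $t>0$, then $\E F(\Sigma)-\E F(\Sigma')\to0$ for every $F\in C_b^3(\R)$.
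\end{Theorem}

\begin{proof}
Take the two noises independent. Fix a partition of $[0,T]$ of mesh at most $h_0$ that contains all the $s_j$ and $t_j$. We replace $Z'$ by $Z$ on one interval at a time, from left to right.

Consider the exchange on $[s,s+h]$. Only the indices $j$ with $[s,s+h]\subset[s_j,t_j]$ are affected. For them, put $u_j=Z_{s_j,s}\ph_j$ and $v_j=(Z'_{s+h,t_j})^*\psi_j$. The two hybrid sums are $Y+X$ and $Y+X'$, where
\[X=\sum_j\ip{v_j,(Z_{s,s+h}-S_\e(h))u_j},\]
and $X'$ is defined in the same way with $Z'_{s,s+h}$. The variable $Y$ is measurable with respect to the $\si$-algebra $\mathcal H$ generated by the noises outside $[s,s+h]$. The families $(u_j)$ and $(v_j)$ and the two middle operators are independent.

By \eqref{FK} and monotonicity in time,
\[|\E\,u_{j_1}\otimes\dots\otimes u_{j_N}|\le c\,U_N(T)1,\qquad|\E\,v_{j_1}\otimes\dots\otimes v_{j_N}|\le c\,U_N'(T)1.\]
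For $N=2,4$, these functions are bounded in $L^{12}$ by Lemma \ref{U}. Applying Lemma \ref{centered} to each term of $X$, we get $\E X^2\le ch^{5/6}$ and $\E X^4\le ch^{5/4}$. Therefore
\[\E|X|^3\le(\E X^2\,\E X^4)^{1/2}\le ch^{25/24},\]
and the same holds for $X'$.

Given $\mathcal H$, both $X$ and $X'$ are centered. With $D=U_2(h)-U_2'(h)$,
\[\E[X^2-X'^2\,|\,\mathcal H]=\sum_{j,k}\ip{v_j\otimes v_k,D(u_j\otimes u_k)}.\]
The second moment of each term on the right is
\[\ip{\E(v_j\otimes v_k)^{\otimes2},(D\otimes D)\,\E(u_j\otimes u_k)^{\otimes2}}\le c\|D\|^2.\]
Taylor's formula now yields $|\E F(Y+X)-\E F(Y+X')|\le c\|D\|+ch^{25/24}$. Summing over the partition, we find $\limsup|\E F(\Sigma)-\E F(\Sigma')|\le ch_0^{1/24}$, where $h_0$ is arbitrary.
\end{proof}

\section{From the channel $G_\e$ to the graph $\Gamma$}

We begin with the two-particle problem. For $\A_2<\la$, we have $U_2(t)=f_t((\la-\A_2)^{-1})$, where $f_t(x)=e^{t(\la-1/x)}$ is continuous on $[0,\infty)$. So norm convergence of the resolvent, for one such $\la$, implies norm convergence of $U_2(t)$ for every $t>0$.

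\begin{Lemma}\label{twoN}
Under {\rm(N)}, $U_2(t)$ converges in operator norm to a limit that depends only on $G$, $t$ and $\kappa$. If $\kappa=0$, the limit is $S_0(t)^{\otimes2}$.
\end{Lemma}

\begin{proof}
We pass to the limit in \eqref{res}, with $N=2$ and $\la$ large. By Lemma \ref{heat}, $\G_\la$ converges in norm. If $\kappa=0$, then $\|(\si^{-1}-K_\la)^{-1}\|\to0$ and we are done. Assume that $\kappa>0$. Define the contraction $J:H\to\X_2$ by $Jf(z_1,z_2)=f(z_1)$. Since $\d/\e\to0$, we have $J^*J\to I$ strongly.

\emph{Step 1: long times.} Let $V_t:L^2(G^2)\to H$ have the kernel $p^0_t(z,z_1)p^0_t(z,z_2)$. For fixed $t>0$,
\[\|\T S_\e(t)^{\otimes2}-JV_t\|_\HS^2\le c_t\|S_\e(t)-S_0(t)\|_\HS^2+c_t\iint r(z,z')\,|p_t^0(z,\cdot)-p^0_t(z',\cdot)|_2^2\,dz\,dz'.\]
The right side vanishes in the limit, by Lemma \ref{heat} and the continuity of translations in $L^2$. By \eqref{k}, \eqref{TG} and dominated convergence,
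\begin{equation}\label{long}
\|\T\G_\la-JV\|\to0,\qquad\|K^>-J\bar KJ^*\|\to0.
\end{equation}
Here $V=\int_0^\infty e^{-\la t}V_t\,dt$ is compact, and $\bar K=\int_0^\infty e^{-\la t}V_{t/2}V_{t/2}^*\,dt$ is bounded.

\emph{Step 2: short times.} Let $\Lambda=\si^{-1}-K^<$. We show that
\begin{equation}\label{short}
J^*\Lambda^{-1}J\to\kappa I\quad\text{strongly}.
\end{equation}
By Lemma \ref{K}, $\Lambda\ge\mu:=m-c\e$, and $\mu\to1/\kappa$. Hence
\[0\le\mu^{-1}-\Lambda^{-1}\le\mu^{-2}(\Lambda-\mu).\]
It is therefore enough to prove that, for $f\in C_c^\infty(G)$,
\begin{equation}\label{lower}
\ip{Jf,K^<Jf}\ge\Big(\frac\e{2\pi}\log\frac1\d\Big)|f|_2^2-o(1).
\end{equation}
Indeed, $|Jf|_{\X_2}=|f|_2$ for $n$ large, so that \eqref{lower} gives $\ip{Jf,(\Lambda-\mu)Jf}\to0$.

By the symmetry of its kernel, $\ip{Jf,K^<Jf}$ equals $\ip{(Jf)^2,K^<1}$ minus the term
\[\frac12\int_0^\tau e^{-\la t}\!\int r(z_1,z_2)\,r(z_1',z_2')\,p_t(z_1,z_1')\,p_t(z_2,z_2')\,(f(z_1)-f(z_1'))^2\,dz\,dz'\,dt.\]
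Bounding $p_t(z_2,z_2')$ by $k(t)$, we see that this term is at most
\[\int_0^\tau k(t)\ip{f,f-S_\e(t)f}\,dt\le c\e\tau\En_\e(f)\le c_f\,\e^3.\]

Now let $z_1\in\operatorname{supp}f$ and $r(z_1,z_2)>0$. In $G_\e$, these two points are at distance at most $\d$ from each other and at least $\e/c_f$ from the wall. Let $B,B'$ be independent planar Brownian motions started from them. Then
\[\E R_\d(B_t-B_t')\ge\frac{e^{-\d^2/t}}{4\pi t}.\]
Conditioning on one path, we see that the event that it meets the wall contributes at most $ct^{-1}e^{-\e^2/(c_f't)}$ to this expectation. Until they meet the wall, the free and the reflected paths coincide. It follows that
\[K^<1(z_1,z_2)\ge\e\int_0^\tau\frac{e^{-\la t-\d^2/t}}{4\pi t}\,dt-c\e\ge\frac\e{2\pi}\log\frac1\d-\frac\e\pi\log\frac1\e-c\e.\]
This proves \eqref{lower}, and hence \eqref{short}.

\emph{Conclusion.} Take $\la$ so large that $\|\Lambda^{-1}\|\,\|K^>\|\le1/2$ for large $n$. Then $(\si^{-1}-K_\la)^{-1}=\sum_{j\ge0}\Lambda^{-1}(K^>\Lambda^{-1})^j$, uniformly in $n$. By \eqref{long}, \eqref{short} and the compactness of $V$, the last term of \eqref{res} converges in norm to $\sum_{j\ge0}\kappa^{j+1}V^*\bar K^jV$.
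\end{proof}

Next, we exhibit one sequence of type (N) for which the limit can be computed by averaging.

\begin{Lemma}\label{ref}
Let $\kappa>0$, $\d=\e^3$ and $\si=\kappa$. Then {\rm(N)} holds, and $Z_{s,t}\ph\to\bar Z_{s,t}\ph$ in $L^2(\Omega;H)$ for $s<t$ and $\ph\in L^\infty(G)$. If $\inf\ph>0$, then almost surely $\bar Z_{s,t}\ph>0$ almost everywhere.
\end{Lemma}

\begin{proof}
We have $m=\kappa^{-1}-\frac{3\e}{2\pi}\log\frac1\e$, so that (N) holds. Let $s=0$, $u(t)=Z_{0,t}\ph$ and $w(t)=\bar Z_{0,t}\ph$. Since $r\le c\e^{-5}$, for $f\in H$ we have
\[\|S_\e(t)fQ\|_\HS^2=\iint p_{2t}(z,z')\,r(z,z')f(z)f(z')\,dz\,dz'\le k_\e(t)|f|_2^2,\qquad k_\e=\min\{k,c\e^{-5}\}.\]
Here $\int_0^\tau k_\e\to0$, and $k_\e\le c(1+t^{-3/4})$ for $t\ge\tau$. Gronwall's argument, with a weight $e^{-\la t}$, shows that $\E|u(t)|_2^2$ is bounded on $[0,T]$, uniformly for small $\e$. Moreover, $D_\e(t)=\E|u(t)-w(t)|_2^2$ satisfies
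\begin{align*}
D_\e(t)\le{}&3\kappa\int_0^tk_\e(t-s)D_\e(s)\,ds+3|S_\e(t)\ph-S_0(t)\ph|_2^2\\
&+3\kappa\int_0^t\E\|S_\e(t-s)w(s)Q-S_0(t-s)w(s)Q_0\|_\HS^2\,ds.
\end{align*}
For fixed $t>0$ and $f\in H$, we have $\|S_\e(t)fQ-S_0(t)fQ_0\|_\HS\to0$. For bounded $f$ this follows from Lemma \ref{heat} and the strong convergence $Q^*\to Q_0^*$, and the general case follows by density. So the last two terms vanish in the limit. By Fatou's lemma, the bounded function $D=\limsup D_\e$ satisfies $D(t)\le c\int_0^t(t-s)^{-3/4}D(s)\,ds$. Hence $D=0$.

Now let $\inf\ph>0$, and shift $dW$ by $h\,ds$, with $h\in L^2\cap L^\infty([0,t]\times\R^2)$. By the Feynman--Kac formula, $u(t,z)$ is multiplied by a factor between $1/C$ and $C$, where $C=e^{\sqrt\kappa\,t|h|_\infty}$. The shifted law is equivalent to the original one, so the same is true of $w(t,z)$. Thus, for almost every $z$, the event $\{w(t,z)=0\}$ is invariant under the rational multiples of the elements of a fixed orthonormal basis of such $h$. By the Gaussian zero-one law \cite[Section 2.5]{Bo}, it has probability $0$ or $1$. As $\E w(t,z)\ge\inf\ph$, the probability is $0$.
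\end{proof}

We are now in a position to prove our main theorem. We denote by $\mathcal M(\Gamma)$ the space of finite measures on $\Gamma$, with the weak topology.

\begin{Theorem}\label{main}
Assume that $\e\to0$, $\d/\e\to0$ and $m\to m_\infty\in[-\infty,+\infty]$. Let $0\le u_0\in L^\infty(G)$ and $u(t)=Z_{0,t}u_0$. If $m_\infty>0$, let $\bar Z$ and $\bar u$ be the solutions on the graph with $\kappa=1/m_\infty$. Then the following hold.
\begin{enumerate}
\item For finitely many times $s_j<t_j$ and bounded functions $\ph_j,\psi_j$, the vector $(\ip{\psi_j,Z_{s_j,t_j}\ph_j})_j$ converges to $(\ip{\psi_j,\bar Z_{s_j,t_j}\ph_j})_j$, in law and with all its moments.
\item The process $u^\wedge\nu$ converges in law to $\bar u\,\nu$ in $C([0,T];\mathcal M(\Gamma))$, for every $T>0$.
\item Let $h=h_n\to0$ with $\e\log\frac1h\to0$. Then $S_\e(h)u(t)\to\bar u(t)^\vee$ in law in $H$, jointly for finitely many times $t>0$. If $\inf u_0>0$, then also
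\[\log S_\e(h)u(t)\longrightarrow\log\bar u(t)^\vee\]
in law, for the topology of convergence in measure on $G$.
\end{enumerate}
If instead $m_\infty\le0$, then $\sup_{t\ge t_0}|u(t)|_1\to0$ in probability, for every $t_0>0$.
\end{Theorem}

\begin{proof}
\emph{Step 1.} If $\kappa=0$, the variances in (1) vanish by Lemma \ref{twoN}, and the means converge by \eqref{strong}. If $\kappa>0$, we compare the given sequence with that of Lemma \ref{ref}. By Lemma \ref{twoN}, Theorem \ref{compare} applies. Together with Lemma \ref{ref} and the Cram\'er--Wold theorem, it gives the convergence in law. Moments of all orders are bounded by Lemma \ref{U}, so they converge as well.

\emph{Step 2.} If $f$ is Lipschitz on $\Gamma$, then $f^\vee\in H^1(G)$ and $\En_\e(f^\vee)$ does not depend on $\e$. By \eqref{tight}, the processes $\ip{u(\cdot),f^\vee}$ are tight in $C([0,T])$. Such $f$ are dense in $C(\Gamma)$ and include the constants, and the measures $u^\wedge\nu$ are positive. Therefore $u^\wedge\nu$ is tight, and its limit is identified by (1).

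\emph{Step 3.} Let $h\le a\le1$ and $P=S_\e(h)-S_\e(a)$. By the It\^o isometry and the first bound in \eqref{M},
\[\E|Pu(t)|_2^2\le|PS_\e(t)u_0|_2^2+c\int_0^t\sup|\Theta_s|\,ds,\]
where $\Theta_s$ is the kernel of $P^2S_\e(2s)$. By the spectral theorem, this nonnegative operator is bounded above both by $S_\e(h+s)$ and by $c(a/s)^2S_\e(s)$. The kernel of a nonnegative operator is largest on the diagonal. So $|\Theta_s|\le k(h+s)$, which we use for $s<a$, and $|\Theta_s|\le c(a/s)^2k(s)$, which we use for $s>a$. We obtain
\begin{equation}\label{avg}
\E|S_\e(h)u(t)-S_\e(a)u(t)|_2^2\le c\Big(\frac{a^2}{t^2}+\e\log\frac2h+a^{1/4}\Big).
\end{equation}

For any Hilbert--Schmidt operator $O$, we have $\E|Ou(t)|_2^2\le\|O^*O\|_\HS|U_2(t)u_0^{\otimes2}|_2\le c\|O\|_\HS^2$. Thus, for fixed $a$, we may replace $S_\e(a)$ first by $S_0(a)$ and then by a finite rank operator with bounded kernel, with an arbitrarily small error. By (1), $S_\e(a)u(t)\to S_0(a)\bar u(t)^\vee$ in law, jointly in $t$. Letting $a\to0$ and using \eqref{avg} proves the first part of (3).

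The map $f\mapsto\log f$ is continuous from $\{f\in H:f>0\text{ a.e.}\}$ to the topology of convergence in measure. The second part therefore follows from Lemma \ref{ref}; for $\kappa=0$ the positivity of $\bar u$ is clear.

\emph{Step 4.} Let $m_\infty\le0$. Fix $\kappa\in(0,\infty)$, and define $\beta'$ by requiring that $(\e,\d,\beta')$ has $m'=1/\kappa$. Then $\beta'<\beta$ for large $n$. Write $\beta W=\beta'W_1+(\beta^2-\beta'^2)^{1/2}W_2$, with $W_1$ and $W_2$ independent. By the Feynman--Kac formula, $\E[u\,|\,W_1]$ is the solution with intensity $\beta'$. Jensen's inequality and (1) give
\[\limsup\E|u(t_0)|_1^{1/2}\le\E\bar M_{t_0}^{1/2},\qquad\bar M_t=\int_\Gamma\bar u(t)\,d\nu.\]
The process $\bar M$ is a nonnegative continuous martingale, and
\[d\ip{\bar M}_t=\kappa|\bar u(t)^\vee|_2^2\,dt\ge\kappa|G|^{-1}\bar M_t^2\,dt.\]
By It\^o's formula, $\E\bar M_{t_0}^{1/2}\le|u_0|_1^{1/2}e^{-\kappa t_0/(8|G|)}$. Since $\kappa$ is arbitrary, $\E|u(t_0)|_1^{1/2}\to0$. As $|u(t)|_1^{1/2}$ is a nonnegative supermartingale, the maximal inequality ends the proof.
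\end{proof}

\begin{Remark}\label{rem:chaos}
Suppose that $0<\kappa<\infty$ and $\e\log\frac1\d\to\infty$, so that $\si\to0$. The component of $M_t$ in the $j$-th Wiener chaos of $W$, for $j\ge1$, has a variance that is nondecreasing in $t$. This variance is therefore at most
\[\la e^{\la t}\si^j\ip{\T\G_\la1,K_\la^{j-1}\T\G_\la1}\le c\si\to0.\]
If $M_t$ converged in probability, it would converge in $L^2(\Omega)$ by \eqref{M}, and the limit would be constant. This contradicts Theorem \ref{main}. Hence, unlike in \cite{CF,CH}, there is no strong convergence in this regime.
\end{Remark}

\section{From the stochastic heat flow to the KPZ equation}

It remains to remove the mollification at fixed width. By Theorem \ref{compare}, this is again a two-particle problem.

\begin{Lemma}\label{twoC}
Under {\rm(C)}, $U_2(t)$ converges in operator norm to a limit that depends only on $G_\e$, $t$ and $\theta$. For some $t$, the limit of $\operatorname{Var}M_t$ is positive.
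\end{Lemma}

\begin{proof}
Replacing $G$ by $G_\e$, we may assume that $\e=\tau=1$. Write $z_{1,2}=z\pm\d w/2$. This identifies $\X_2$ with the range of the projection $\chi=1_{\{z_1,z_2\in G\}}$ in the fixed space $\mathbb Y=L^2(\R^2\times\R^2,R(w)\,dz\,dw)$. Let $\iota:L^2(\R^2)\to\mathbb Y$ be the embedding onto the functions that do not depend on $w$. Let $K^0$ be the operator $K_\la$ of the whole plane, acting on $\mathbb Y$.

\emph{Step 1: the plane.} The following computation is classical \cite{AGHH,BC98}. Take the Fourier transform in $z$, with dual variable $\eta$, and put $\mu^2=\la+|\eta|^2/4$. For each $\eta$, the operator $K^0$ acts on $L^2(R\,dw)$. Its kernel is the Green function of $\mu^2-\Delta$ at $\d(w-w')$, that is,
\[\frac1{2\pi}\Big(\log\frac2{\mu\d}-\gamma-\log|w-w'|\Big)+o(1).\]
Split $L^2(R\,dw)$ into the constants and their orthogonal complement. By \eqref{window}, the block of $\beta^{-2}-K^0$ on the constants tends to $(\log\mu^2-\theta)/4\pi$. The block on the complement is $\beta^{-2}+O(1)$, which diverges, and the other two blocks are bounded. Also, as in Lemma \ref{K}, $\beta^{-2}-K^0\ge\frac1{4\pi}\log\la-c$. So, for $\la$ large,
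\begin{equation}\label{free}
(\beta^{-2}-K^0)^{-1}\to\iota\,O_\theta^{-1}\iota^*\ \text{ strongly},\qquad O_\theta=\tfrac1{4\pi}\big(\log(\la-\tfrac14\Delta)-\theta\big).
\end{equation}

\emph{Step 2: the wall.} Define $\tilde K=\chi K_\la\chi+(1-\chi)K^0(1-\chi)$ and $P=\tilde K-K^0$. We have $P=\int_0^\infty e^{-\la t}P_t\,dt$. The kernel of $P_t$ vanishes unless one of its two arguments lies in $G^2$, and its absolute value is at most
\[q_t^\partial\otimes q_t+q_t\otimes q_t^\partial+g_t^\partial\otimes g_t+g_t\otimes g_t^\partial.\]
By Lemma \ref{wall} and Step 1 of Lemma \ref{K}, for $1<p<\infty$ the operators $P$ and $P^{<a}:=\int_0^ae^{-\la t}P_t\,dt$ are bounded on $L^p(R\,dz\,dw)$, uniformly in $\d$, $a$ and $\la\ge1$.

For fixed $t$, the kernel of $P_t$ converges almost everywhere to a kernel that involves neither $w,w'$ nor $\rho$. By dominated convergence, it converges in Hilbert--Schmidt norm. Hence $P-P^{<a}$ converges in norm, for each $a>0$.

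Let $f$ be bounded and supported where $z$ lies in a compact set disjoint from $\partial G$. For small $\d$, the bound on the probability of meeting the wall gives
\[|P^{<a}f|_1\le c_f\int_0^at^{-1}e^{-1/(c_ft)}\,dt.\]
Since $|P^{<a}f|_4$ is bounded, $|P^{<a}f|_2\to0$ as $a\to0$, uniformly for small $\d$. Such $f$ are dense in $\mathbb Y$. It follows that $P\to\iota\hat P\iota^*$ strongly, for a bounded symmetric operator $\hat P$ that does not depend on $\rho$.

\emph{Conclusion.} For $\la$ large, $\|(\beta^{-2}-K^0)^{-1}\|\,\|P\|\le1/2$. By \eqref{free} and the Neumann series,
\[(\beta^{-2}-\tilde K)^{-1}\to\iota(O_\theta-\hat P)^{-1}\iota^*\quad\text{strongly}.\]
The operator $\tilde K$ commutes with $\chi$ and agrees with $K_\la$ on its range, so it may replace $K_\la$ in \eqref{res}. As in \eqref{long}, $\T\G_\la\to\iota V$ in norm, where the compact operator $V$ is now built from $p_t$ and is extended by zero outside $G$. Therefore
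\[(\la-\A_2)^{-1}\to\G_\la+V^*(O_\theta-\hat P)^{-1}V\quad\text{in norm}.\]
Finally, $\int_0^\infty e^{-\la t}\operatorname{Var}M_t\,dt$ converges to $\la^{-2}\ip{1_G,(O_\theta-\hat P)^{-1}1_G}$, which is positive.
\end{proof}

We identify $Z_{s,t}$ with the random measure $Z_{s,t}(z,z')\,dz\,dz'$ on $\bar G\times\bar G$.

\begin{Theorem}\label{shf}
Under {\rm(C)}, the finite-dimensional distributions of $(Z_{s,t})_{s<t}$ converge to those of a family of random measures $(\mathcal Z^{\e,\theta}_{s,t})_{s<t}$. Its law depends only on $G_\e$ and $\theta$. It is not deterministic, has mean $S_\e(t-s)$, and is independent over disjoint time intervals. For $0\le u_0\in C(\bar G)$, the process $Z_{0,\cdot}u_0$ converges in law to $\mathcal Z^{\e,\theta}_{0,\cdot}u_0$ in $C([0,T];\mathcal M(\bar G))$.
\end{Theorem}

\begin{proof}
The total mass of $Z_{s,t}$ has mean $|G|$, so the random measures are tight. Consider two sequences of type (C), with the same $\theta$ and arbitrary mollifiers, along which they converge. By Lemma \ref{twoC} and Theorem \ref{compare}, the two limits have the same joint laws when tested against products $\psi\otimes\ph$ of continuous functions. Hence they coincide. Independence passes to the limit, and so do the mean and the variance, by Lemma \ref{U}. The last claim follows from \eqref{tight}, applied to $f\in C^1(\bar G)$.
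\end{proof}

\begin{Corollary}\label{cor}
Let $\e\to0$ and $\e\theta_\e\to-4\pi/\kappa$, with $\kappa\in[0,\infty)$. Then the convergences in law {\rm(1)--(3)} of Theorem \ref{main} hold with $\mathcal Z^{\e,\theta_\e}$ in place of $Z$, for $u_0,\ph_j,\psi_j\in C(\bar G)$. If $\liminf\e\theta_\e\ge0$, then the total mass of $\mathcal Z^{\e,\theta_\e}_{0,t}u_0$ tends to $0$ in probability, for every $t>0$.
\end{Corollary}

\begin{proof}
Each of these statements concerns a random variable with values in a separable metric space. For fixed $\e$, this variable converges in law as $\d\to0$, by Theorem \ref{shf}. For (3), note that the kernel of $S_\e(h)$ is continuous and positive on $\bar G\times\bar G$, and that the logarithms follow from the first part of (3) as before.

Given $\e_n\to0$, choose $\d_n\le\e_n^2$ and $\beta_n$ so that the left side of \eqref{window} equals $\theta_{\e_n}$. Take $\d_n$ so small that the law of the variable is within $1/n$ of its limit, in the Prokhorov distance. Then
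\[m=-\frac{\e(\theta_\e-c_\rho)}{4\pi},\]
and Theorem \ref{main} applies, along subsequences in the case of extinction.
\end{proof}

\begin{Remark}\label{rem:strip}
Let $G=\R\times(0,1)$. Choose a smooth, bounded, convex domain $G^L\subset G$ that agrees with $G$ on $\{|x|\le L\}$ and has just two points with vertical tangent. Suppose that $\psi$ is supported in $\{|x|\le L_0\}$. The reflected paths in the two channels coincide until they reach $|x|=L$. So the Feynman--Kac formula gives, for all $\e,\d,\beta$,
\[\E\big|\ip{\psi,Z_{s,t}\ph}-\ip{\psi,Z^L_{s,t}\ph}\big|\le2|\ph|_\infty|\psi|_1\,\mathbb P\Big(\sup_{[0,t-s]}|B|\ge L-L_0\Big),\]
where $B$ is a standard linear Brownian motion. The two limiting equations satisfy the same bound, as one sees by mollifying their noise in $x$. Let $L\to\infty$. The finite-dimensional convergence in Theorem \ref{main}(1), Theorem \ref{shf} and Corollary \ref{cor} then extends to the strip, for compactly supported test functions. In this case the limit \eqref{eq:graph} is the classical equation $\partial_t\bar u=\frac12\partial_x^2\bar u+\sqrt\kappa\,\bar u\,\bar\xi$ on $\R$.
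\end{Remark}

\end{document}
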